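\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\def\proof{\noindent{\bf Proof.}\hspace{1mm}}
\def\qed{$\Box$\medbreak}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\ma}{{\mathfrak A}}
\newcommand{\F}{{\cal F}}
\newcommand{\Th}{\mathrm{Th}}

\title{The Weak Beth Property of Keisler's Logic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A logic has the {\em weak Beth property} if every sentence that
singles out exactly one relation on each structure can be replaced by
an explicit definition. We prove in ZFC that the logic $L(Q_1)$ of the
quantifier ``there exist uncountably many'' has this property. This
solves a problem of H.~Friedman. Mekler and Shelah had shown that a
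positive answer is consistent. More generally, $L(Q_{\alpha+1})$ has
the weak Beth property whenever Keisler's axioms are complete for it.
The main tool is a two-cardinal construction with many automorphisms:
every consistent countable theory of $L(Q_1)$ has a model with only
countably many orbits of finite tuples.
\end{abstract}

\section{Introduction}

Background on generalized quantifiers and on definability in abstract
logics can be found in \cite{BF} and \cite{Va}. The logic
$L(Q_\alpha)$ extends first order logic by the quantifier ``there
exist at least $\aleph_\alpha$''. Many basic properties of these
logics are known only under set theoretic hypotheses. Shelah and
V\"a\"an\"anen \cite{SV} therefore looked for implications between
such properties that are provable in ZFC, and they did this for
completeness and compactness. We take up another classical property
of first order logic, Beth's definability theorem.

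Let $\phi$ be a sentence in a vocabulary $\tau\cup\{R\}$. A {\em
solution} of $\phi$ in a $\tau$-structure $A$ is a relation $R$ with
$(A,R)\models\phi$. A logic has the {\em Beth property} if, whenever
$\phi$ has at most one solution in each structure, a single
$\tau$-formula defines all these solutions. The {\em weak Beth
property} asks for the same conclusion when $\phi$ has exactly one
solution in each structure. The following is known.

\begin{itemize}
\item The weak Beth property fails for $L(Q_0)$, where arithmetical
truth has an implicit definition. See \cite{Li}.

\item The logic $L(Q_1)$ is axiomatizable and countably compact
\cite{Ke}, but the Beth property fails for it \cite{F73}. The question
whether it has the weak Beth property goes back to Friedman
\cite{F73,F75}.

\item It is consistent with ZFC that $L(Q_1)$ has the weak Beth
property. This is a theorem of Mekler and Shelah \cite{MS}.
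\end{itemize}

To our knowledge it has remained open whether the last statement is a
theorem of ZFC. Keisler's Completeness Theorem makes the uniqueness of
solutions absolute. It does not do the same for their existence in all
structures, an assertion of the same logical form as ``every Aronszajn
tree is special''.

We prove that $L(Q_1)$ has the weak Beth property in ZFC. We also
obtain an implication of the kind sought in \cite{SV}: if Keisler's
logic frame for $L(Q_{\alpha+1})$ is complete, then $L(Q_{\alpha+1})$
has the weak Beth property. Both results follow from
Theorem~\ref{main}. It says that if $\phi$ is not equivalent to an
explicit definition, then there is a consistent sentence in none of
whose models $\phi$ has exactly one solution.

Section~2 shows that a unique solution which respects the types of a
sufficiently rich model is definable. In Section~3 we assume that there
is no definable solution and force a model with no solution at all.
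The idea of attacking the problem by forcing is from \cite{MS}, but we
prove what we need. The essential new step is in Section~4, where we
expand this model and replace it by an equivalent one with very many
automorphisms. These automorphisms certify the absence of a unique
solution, and in Section~5 the Completeness Theorem brings the
certificate back to the ground model.

\section{Type Structures}

Vocabularies are countable and relational. Function symbols can be
replaced by their graphs, with their axioms put into the theory
$\Gamma$ of Theorem~\ref{main}. We write $L(Q)$ for the common syntax
of the logics $L(Q_\alpha)$. In the {\em $\alpha$-interpretation} $Q$
is read as $Q_\alpha$. Unless something else is said, $\alpha=1$.
Consistency and $\vdash$ refer to Keisler's axioms. These are sound
whenever $\aleph_\alpha$ is regular, and every consistent countable
theory has a model of size at most $\aleph_1$ in the
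$1$-interpretation \cite{Ke}.

Fix a sentence $\phi$ with a distinguished $d$-ary predicate $R$. We
write $\theta(\psi)$ for the result of substituting the formula
$\psi(x_0,\ldots,x_{d-1})$ for $R$ in $\theta$. In this section and the
next, $T$ is the complete $L(Q)$-theory of a structure whose vocabulary
contains the symbols of $\phi$ other than $R$, but not $R$. We say that
$T$ {\em has a definable solution} if $\phi(\psi)\in T$ for some
$\psi$.

If each $L(Q)$-formula is treated as a predicate, $T$ becomes a
complete first order theory. Let $S_n$ be the compact space of its
complete $n$-types. For $q(\bar x,y)\in S_{n+1}$, let $q^-\in S_n$ be
the restriction of $q$ to $\bar x$. Call $q$ {\em big} if
$Qy\,\psi\in q^-$ for all $\psi\in q$.

\begin{definition}
The {\em type structure} $\bS(T)$ is the many-sorted first order
structure with sorts $S_n$, $n<\omega$, and with
\begin{enumerate}
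\item for each $s:m\to n$, the map $s^*:S_n\to S_m$ that sends the
type of $\bar a$ to the type of $\bar a\circ s$,
\item for each formula $\psi(x_0,\ldots,x_{n-1})$, the predicate
$[\psi]=\{p\in S_n:\psi\in p\}$,
\item on each $S_{n+1}$, a predicate for the big types.
\end{enumerate}
\end{definition}

We use the same notation in any structure $O$ of this vocabulary. In
$\bS(T)$ the following holds.
\begin{itemize}
\item[(E)] $\exists y\,\psi\in p$ if and only if $p=q^-$ for some
$q\in[\psi]$, and $Qy\,\psi\in p$ if and only if $p=q^-$ for some big
$q\in[\psi]$.
\end{itemize}
For the second part, suppose $Qy\,\psi\in p$. A finite union of
countable sets is countable, so the set
$p\cup\{\psi\}\cup\{\neg\chi:\neg Qy\,\chi\in p\}$ is finitely
satisfiable. Any completion of it is big.

\begin{definition}
A {\em labelling} of a structure $A$ by $O$ consists of maps
$\ell:A^n\to O_n$, $n<\omega$, such that
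\begin{enumerate}
\item[(L1)] $\ell(\bar a\circ s)=s^*\ell(\bar a)$,
\item[(L2)] $A\models P(\bar a)$ if and only if $\ell(\bar a)\in[P]$,
where $P$ is a relation symbol or equality,
\item[(L3)] if $q^-=\ell(\bar a)$, then $\ell(\bar a,b)=q$ for some
$b$. We say that such a $b$ {\em realizes $q$ over $\bar a$}.
\end{enumerate}
The labelling is {\em standard} in the $\alpha$-interpretation if
moreover
\begin{enumerate}
\item[(L4)] $|O_n|<\aleph_\alpha$ for all $n$,
\item[(L5)] if $q^-=\ell(\bar a)$, then $q$ is big if and only if it
has at least $\aleph_\alpha$ realizations over $\bar a$.
\end{enumerate}
\end{definition}

If $O\equiv\bS(T)$, then $O_0$ is a singleton, and so every labelling
by $O$ is onto by (L3). A back-and-forth argument also gives:
\begin{itemize}
\item[(B)] Suppose $A$ and $A'$ are countable and labelled by the same
$O\equiv\bS(T)$, and $\bar a\in A^n$ and $\bar a'\in(A')^n$ have the
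same label. Then some label preserving isomorphism from $A$ onto $A'$
sends $\bar a$ to $\bar a'$.
\end{itemize}

Let $X$ be a new unary predicate on the sort $O_d$. To each
$L(Q)$-formula $\theta(x_0,\ldots,x_{n-1})$, possibly containing $R$,
we assign a first order formula $\hat\theta(p)$, where $p$ has sort
$O_n$. The translation commutes with the connectives, and
\[
\begin{array}{lcl}
P(\bar x\circ s)&\mbox{becomes}&s^*p\in[P],\\
R(\bar x\circ s)&\mbox{becomes}&s^*p\in X,\\
\exists y\,\theta(\bar x,y)&\mbox{becomes}&
 \exists q\,(q^-=p\wedge\hat\theta(q)),\\
Qy\,\theta(\bar x,y)&\mbox{becomes}&
 \exists q\,(q^-=p\wedge q\mbox{ is big}\wedge\hat\theta(q)).
\end{array}
\]
We call $X\subseteq O_d$ a {\em solution in $O$} if
$(O,X)\models\exists p\,\hat\phi(p)$.

\begin{lemma}\label{translation}
\begin{enumerate}
\item Suppose $\aleph_\alpha$ is regular and $\ell$ is a labelling of
$A$ by $O$ that is standard in the $\alpha$-interpretation. Then in
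this interpretation
\[(A,\ell^{-1}X)\models\theta(\bar a)\iff
(O,X)\models\hat\theta(\ell(\bar a)).\]
For a given $\theta$, only finitely many instances of (L1)--(L5) are
needed.
\item In $(\bS(T),[\psi])$ the formula $\hat\theta$ defines
$[\theta(\psi)]$.
\end{enumerate}
In particular, a structure with a standard labelling by some
$O\equiv\bS(T)$ is a model of $T$.
\end{lemma}

\proof Both parts go by induction on $\theta$. In part 1 the step for
$\exists$ is (L3). For $Q$, the induction hypothesis shows that the set
defined by $\theta(\bar a,y)$ is a union of sets of the form
$\{b:\ell(\bar a,b)=q\}$. By (L4) and regularity the union has size at
least $\aleph_\alpha$ just in case one of these sets does, and (L5)
applies. In part 2 the quantifier steps are (E). \qed

Suppose $B$ and $B'$ are labelled by $O$. We write $B\sqsubset B'$ if
$B$ is a substructure of $B'$ with the induced labelling and, whenever
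$\bar a\in B^n$ and $q^-=\ell(\bar a)$,
\[q\mbox{ is realized over $\bar a$ in }B'\setminus B\iff
q\mbox{ is big}.\]
This relation is transitive. The union of a $\sqsubset$-chain with no
last member is labelled by $O$ and is a $\sqsubset$-extension of each
member. The next lemma is a form of Vaught's two-cardinal argument
\cite{MV}.

\begin{lemma}\label{vaught}
Let $\Sigma\supseteq\Th(\bS(T))$ be a consistent countable first order
theory, possibly with additional predicates. Then $\Sigma$ has a
countable model $O$ such that some countable structure is labelled by
$O$, and every such structure has a countable $\sqsubset$-extension.
Hence some model of $T$ has a standard labelling by $O$.
\end{lemma}

\proof Take $A\models T$ and a countable $A_0\prec_{L(Q)}A$ that
includes every countable set definable with parameters from $A_0$.
Treating formulas as predicates, let $(M',M)$ be an $\omega$-saturated
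elementary extension of $(A,A_0)$. Types label both $M$ and $M'$ by
$\bS(T)$. Consider a type over a tuple from $M$. If it is not big, it
contains a formula all of whose realizations lie in $M$. If it is big,
it is finitely satisfiable in $M'\setminus M$, and so realized there.
Thus $M\sqsubset M'$.

These are first order properties of the structure
$(M',M,\bS(T),\ell)$. By Robinson's Joint Consistency Theorem its
theory is consistent with $\Sigma$. A countable model of both theories
gives $O$ and one pair $B\sqsubset B'$. By (B), every countable
structure labelled by $O$ is isomorphic to $B$. Finally, the union of a
$\sqsubset$-chain of length $\omega_1$ of countable structures
satisfies (L5). \qed

\begin{proposition}\label{definable}
Suppose $\phi$ has at most one solution in each model of $T$. If some
$O\equiv\bS(T)$ has a solution, then $T$ has a definable solution.
\end{proposition}

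\proof Write $\bS=\bS(T)$. No model of $\Th(\bS)$ has two solutions,
for otherwise Lemmas~\ref{vaught} and~\ref{translation} would give a
model of $T$ with two solutions. By Beth's theorem for first order
logic, the solution in $O$ is definable without parameters. Hence $\bS$
itself has a solution $X\subseteq S_d$. We show that $X$ is clopen.

Let $(\bS',X')$ be an $\omega$-saturated elementary extension of
$(\bS,X)$. Define $\pi:S'_n\to S_n$ by $\pi(p)=\{\psi:p\in[\psi]\}$.
This map commutes with the maps $s^*$, preserves and reflects the
predicates $[\psi]$, and sends big elements to big types. Suppose
$q\in S_{n+1}$ and $q^-=\pi(p)$. Since the instances of (E) hold in
$\bS'$, for each $\psi\in q$ there is $q'\in[\psi]$ with $(q')^-=p$,
and $q'$ can be taken big if $q$ is big. By saturation one $q'$ works
for all $\psi\in q$, so that $\pi(q')=q$. Induction on $\theta$ now
gives
\[(\bS',\pi^{-1}X)\models\hat\theta(p)\iff
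(\bS,X)\models\hat\theta(\pi(p)).\]
So $\pi^{-1}X$ and $X'$ are both solutions in $\bS'$, and they must be
equal.

If $q$ is in the closure of $X$, saturation gives $p\in X'$ with
$\pi(p)=q$, whence $q\in X$. Thus $X$ is closed, and for the same
reason so is its complement. Therefore $X=[\psi]$ for some $\psi$, and
$\phi(\psi)\in T$ by Lemma~\ref{translation}(2). \qed

\section{A model which does not have a solution}

A countable labelled structure has many automorphisms, but they need
not extend to a given uncountable one. They do extend to the forcing
that builds an uncountable one.

\begin{proposition}\label{generic}
Suppose the models of $T$ are uncountable, $\phi$ has at most one
solution in each of them, and $T$ has no definable solution. Then in
some forcing extension $T$ has a model with universe $\omega_1$ in
which $\phi$ has no solution.
\end{proposition}

\proof Take $O\equiv\bS(T)$ from Lemma~\ref{vaught}. A condition is a
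structure labelled by $O$ whose universe is a countable ordinal. A
stronger condition is a $\sqsubset$-extension. Since $Qy(y=y)\in T$,
such extensions are proper. The forcing is countably closed, and the
union $A_G$ of a generic filter $G$ has universe $\omega_1$. Its
labelling is standard, so $A_G\models T$.

The uniqueness of solutions in models of $T$ is provable from $T$, so
it persists in $V[G]$. Let $R_G$ be the solution in $A_G$ if there is
one, and let $R_G=\emptyset$ otherwise. We claim that membership in
$R_G$ depends only on labels. If not, some condition $B\in G$ contains
tuples $\bar a,\bar b$ with the same label and forces
$\bar a\in R_{\dot G}$ and $\bar b\notin R_{\dot G}$. By (B) there is a
label preserving automorphism $h$ of $B$ with $h(\bar a)=\bar b$.
Extend $h$ by the identity to a permutation of $\omega_1$. Transport
along $h$ is an automorphism of the forcing below $B$. It turns $G$
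into a generic filter $G'\ni B$ with $V[G']=V[G]$, and $h$ is an
isomorphism from $A_G$ onto $A_{G'}$. By uniqueness $h$ maps $R_G$ onto
$R_{G'}$. So $\bar b\in R_{G'}$, contrary to what $B$ forces.

Thus a solution in $A_G$ would have the form $\ell^{-1}X$. As $O$ is
countable, $X$ would lie in $V$, and by Lemma~\ref{translation} it would
be a solution in $O$. This contradicts Proposition~\ref{definable}.
\qed

\section{A model with many automorphisms}

\begin{definition}
A model of a complete theory $T$ is {\em symmetric} if it has a
standard labelling by some $O\equiv\bS(T)$ such that any two tuples with
the same label are conjugate under an automorphism.
\end{definition}

Let $A$ be any structure with universe $\omega_1$. For a sufficiently
large regular $\chi$, fix a countable $H\prec H(\chi)$ containing the
relations of $A$. Let $\ma$ be the expansion of $A$ by all finitary
relations on $\omega_1$ that belong to $H$, and let $T^*$ be its
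$L(Q)$-theory. We shall build a symmetric model of $T^*$.

In $\ma$ every $L(Q)$-formula is equivalent to an atomic one, and $Qy$
means ``for unboundedly many $y$''. So the types of $T^*$ are the first
order types of $\ma$, and an elementarily equivalent structure is a
model of $T^*$ if its order $<$ is $\aleph_1$-like.

The letter $N$, with or without indices, denotes a countable structure
elementarily equivalent to $\ma$. An element of $N$ is a {\em marker} if
it satisfies the predicate of every club subset of $\omega_1$ in $H$.
We begin with three ways of extending $N$ that respect its partial
elementary maps. The first is an extension by a definable type, as in
\cite{Ga}.

\begin{lemma}\label{top}
There are $N'\succ N$ and a marker $u\in N'$ above all of $N$ such that,
for $\bar y$ in $N$, the type of $(u,\bar y)$ depends only on the type
of $\bar y$.
\end{lemma}

\proof Take in $H$ an ultrafilter $U$ on $\omega_1$ that contains all
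clubs. For each predicate $P(z,\bar y)$, the relation
$P^U=\{\bar y:\{z:P(z,\bar y)\}\in U\}$ is in $H$. The formulas
$P(z,\bar b)$ with $N\models P^U(\bar b)$ form a complete type over $N$.
Let $u$ realize it. \qed

\begin{lemma}\label{reflect}
Let $m$ be a marker of $N$. There are $N'\succ N$ and an elementary
embedding $e:N\to N'$ such that
\begin{enumerate}
\item $e(x)<m$ for all $x$, and $e(x)=x$ for $x<m$,
\item for $\bar x,\bar y$ in $N$, the type of $(e(\bar x),\bar y)$
depends only on the type of $(\bar x,\bar y,m)$.
\end{enumerate}
\end{lemma}

\proof Take new constants $c_x$ for $x\in N$. It suffices to satisfy
the elementary diagram of $N$ together with the sentences
\begin{enumerate}
\item[(a)] $P(c_{\bar x})$, whenever $N\models P(\bar x)$,
\item[(b)] $c_x<m$ for all $x$, and $c_x=x$ for $x<m$,
\item[(c)] $P(c_{\bar x},\bar y)\leftrightarrow P(c_{\bar x'},\bar y')$,
whenever $(\bar x,\bar y,m)$ and $(\bar x',\bar y',m)$ have the same
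type.
\end{enumerate}
Consider finitely many of these sentences, and let $\Delta$ be the set
of predicates occurring in those of the form (a). The set $E$ of all
$\delta<\omega_1$ with $(\delta,\Delta)\prec(\omega_1,\Delta)$ is a
club. It belongs to $H$ because $\Delta$ is finite. For $\delta\in E$
and finite $Z\subseteq\omega_1$, let $W_{\delta,Z}$ be the set of
functions $f:\omega_1\to\delta$ that fix $Z\cap\delta$ pointwise and
preserve the relations of $\Delta$ on $Z$. These sets are nonempty, and
they decrease as $Z$ grows. Choose in $H$ a sequence
$\langle U_\delta:\delta\in E\rangle$ such that $U_\delta$ is an
ultrafilter on ${}^{\omega_1}\delta$ containing every $W_{\delta,Z}$.
For every predicate $P(\bar x,\bar y)$ of $\ma$, the relation
\[P^*(\bar x,\bar y,\delta)\iff\delta\in E\mbox{ and }
\{f:P(f(\bar x),\bar y)\}\in U_\delta\]
is in $H$, so it is again a predicate of $\ma$.

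Given $\delta\in E$, a finite set $Z$ and finitely many predicates $P$,
there is $f\in W_{\delta,Z}$ such that
\[P(f(\bar x),\bar y)\leftrightarrow P^*(\bar x,\bar y,\delta)\]
for these $P$ and all $\bar x,\bar y$ from $Z$. For a fixed size of $Z$
this is a first order statement, since only the values of $f$ on $Z$
matter. Hence it holds in $N$. Apply it there with $\delta=m$, and with
$Z$ the set of elements mentioned in the given sentences. Interpret
$c_x$ as $f(x)$. The sentences (a) and (b) hold by the choice of $f$.
The sentences (c) hold because the truth of $P^*(\bar x,\bar y,m)$
depends only on the type of $(\bar x,\bar y,m)$. \qed

The third lemma replaces a marker by one that many more maps can fix.

\begin{lemma}\label{renew}
Let $m$ be a marker of $N$. There are $N'\succ N$ and a marker $m'<m$
of $N'$, lying above all elements of $N$ below $m$, with the following
property. If $g$ is a partial elementary map of $N$ that either fixes
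$m$ or has its domain and range below $m$, then $g\cup\{(m',m')\}$ is
elementary.
\end{lemma}

\proof Get $N_1\succ N$ and $u$ from Lemma~\ref{top}. Get $e:N_1\to N'$
from Lemma~\ref{reflect} for the marker $m$, and put $m'=e(u)$. Then
$m'$ is a marker and $x=e(x)<m'<m$ for all $x\in N$ below $m$. Let
$\bar y$ be a tuple from the domain of $g$. If $g$ fixes $m$, then
$(u,\bar y,m)$ and $(u,g(\bar y),m)$ have the same type. Hence so do
$(m',\bar y)$ and $(m',g(\bar y))$. In the other case we get this
conclusion by applying $e$ to $(u,\bar y)$ and $(u,g(\bar y))$, which
have the same type. \qed

\begin{definition}
\begin{enumerate}
\item An {\em $n$-marked model} is a triple $(N,\bar m,G)$, where
$\bar m$ is a sequence of markers $m_0<\cdots<m_{n-1}$ of $N$, and $G$
is a countable set of automorphisms of $N$ such that any two tuples of
the same type are conjugate under a member of $G$.

\item The {\em level} of $x\in N$ is the least $i$ with $x<m_i$, or $n$
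if there is none. The {\em level} of $g\in G$ is the least $i\le n$ such
that $g$ fixes all $m_j$ with $i\le j<n$.

\item Let $(N',\bar m',G')$ be $n'$-marked, and let
$s:\{0,\ldots,n\}\to\{0,\ldots,n'\}$ be strictly increasing. An {\em
$s$-embedding} of $(N,\bar m,G)$ into $(N',\bar m',G')$ consists of an
elementary embedding $e:N\to N'$ and a map $e:G\to G'$ such that
\begin{enumerate}
\item $e(g)\circ e=e\circ g$ for $g\in G$,
\item if $x\in N$ has level $i$, then $e(x)$ has level $s(i)$,
\item if $g\in G$ has level $i$, then $e(g)$ has level at most $s(i)$.
\end{enumerate}
\end{enumerate}
\end{definition}

An embedding need not send the chosen markers to chosen markers. The
composite of an $s$-embedding with an $s'$-embedding is an
$(s'\circ s)$-embedding. For $r<n$ define
$s^0,s^1:\{0,\ldots,n\}\to\{0,\ldots,2n-r\}$ by
\begin{equation}\label{shift}
s^0(i)=i,\qquad
s^1(i)=\left\{\begin{array}{ll}i&\mbox{if }i\le r,\\
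i+n-r&\mbox{if }i>r.\end{array}\right.
\end{equation}

\begin{lemma}\label{amalgam}
Let $(N,\bar m,G)$ be $n$-marked and $r<n$. There are a $(2n-r)$-marked
model, an $s^0$-embedding $e^0$ into it and an $s^1$-embedding $e^1$
into it, such that $e^0$ and $e^1$ agree on all elements and
automorphisms of level at most $r$. The new model can be required to
realize any given countable set of types.
\end{lemma}

\proof Apply Lemma~\ref{reflect} to $m_r$, obtaining $e$. On elements,
let $e^0=e$ and let $e^1$ be the inclusion. They agree below $m_r$. With
respect to the $2n-r$ markers
\[e(m_0)<\cdots<e(m_{n-1})<m_r<\cdots<m_{n-1}\]
they act on the levels of elements as $s^0$ and $s^1$.

To each $g\in G$, of level $i$ say, we attach partial elementary maps.
\begin{itemize}
\item If $i\le r$, take $g\cup ege^{-1}$. This is a well-defined
elementary map by Lemma~\ref{reflect}(2), because $g$ fixes $m_r$. It
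fixes $e(m_j)$ for $j\ge i$, and $m_j$ for $j\ge r$.
\item If $i>r$, take two maps. The {\em upper} map is $g$, which fixes
$m_j$ for $j\ge i$. The {\em lower} map is $ege^{-1}$, which fixes
$e(m_j)$ for $j\ge i$ and has its domain and range below $m_r$.
\end{itemize}

Now apply Lemma~\ref{renew} to $m_r,m_{r+1},\ldots,m_{n-1}$ in this
order, each time in the structure constructed so far. When $m'_j$ has
been obtained, add the pair $(m'_j,m'_j)$ to all our maps except the
upper maps with $i>j$. The maps remain elementary. Indeed, the maps with
$i\le r$ and the upper maps with $i\le j$ fix $m_j$. The lower maps have
so far acquired only the points $m'_r,\ldots,m'_{j-1}$, so their domains
and ranges are below $m_j$.

The new markers are
\[e(m_0)<\cdots<e(m_{n-1})<m'_r<\cdots<m'_{n-1}.\]
Replacing $m_j$ by $m'_j$ has not changed the level of any element of
$N\cup e[N]$. Go to an $\aleph_1$-saturated, strongly
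$\aleph_1$-homogeneous elementary extension and extend each of our maps
to an automorphism. Closing off in $\omega$ steps gives a countable
elementary submodel that contains the structure constructed so far, is
invariant under these automorphisms, realizes the given types, and has
enough further automorphisms to form a marked model.

For $i\le r$, let $e^0(g)=e^1(g)$ be the extension of the single map
attached to $g$. For $i>r$, let $e^0(g)$ extend the lower map and
$e^1(g)$ the upper map. The markers fixed by these automorphisms give
the required bounds on their levels. \qed

Lemma~\ref{amalgam} adds elements at all levels, so iterating it
$\omega_1$ times would not give an $\aleph_1$-like model. We iterate it
$\omega$ times and then spread copies of the resulting models over
$\omega_1$. The pattern for this is a simplified $(\omega,1)$-morass,
which plays the part of the fundamental function of \cite{Sh8,SV}.

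\begin{lemma}[Velleman \cite{Ve}; see also \cite{To}]\label{morass}
There are natural numbers $r_k<n_k$ with $n_{k+1}=2n_k-r_k$, and nonempty
sets $\F_k$ of strictly increasing maps from $\{0,\ldots,n_k\}$ to
$\omega_1$, for $k<\omega$, with the following property. Let
$s^0_k,s^1_k$ be the maps (\ref{shift}) for $n_k$ and $r_k$. For
$f\in\F_k$ and $f'\in\F_l$, put $f\le f'$ if $k\le l$ and
\[f=f'\circ s^{\varepsilon_{l-1}}_{l-1}\circ\cdots\circ
s^{\varepsilon_k}_k\]
for some $\varepsilon_k,\ldots,\varepsilon_{l-1}\in\{0,1\}$. Then
$\F=\bigcup_k\F_k$ is directed by $\le$, and the ranges of its members
cover $\omega_1$.
\end{lemma}

This is the ZFC theorem that neat simplified $(\omega,1)$-morasses
exist. We have added one point at the bottom of every level of the
morass, so that the two copies always overlap.

\begin{theorem}\label{symmetric}
Every structure with universe $\omega_1$ has an expansion whose
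$L(Q)$-theory has a symmetric model.
\end{theorem}

\proof We show that $T^*$ has one. By Lemma~\ref{top} and closing off as
above, there is an $n_0$-marked model. Using Lemma~\ref{amalgam} with
$r=r_k$, choose $n_k$-marked models $(N_k,\bar m_k,G_k)$ and embeddings
$e^0_k,e^1_k$ of each into the next. At the same time choose an
increasing chain of countable structures $O^k\prec\bS(T^*)$ so that
$O^k$ contains all types realized in $N_k$, and $N_{k+1}$ realizes all
types in $O^k$. Let $O=\bigcup_kO^k$.

A word $\varepsilon=(\varepsilon_k,\ldots,\varepsilon_{l-1})$ gives, by
composition, a map $s_\varepsilon$ and an $s_\varepsilon$-embedding
$e_\varepsilon$ of the $k$-th marked model into the $l$-th. For two such
words we claim:
\begin{itemize}
\item[($*$)] If $s_\varepsilon(i)=s_{\varepsilon'}(i)$, then
$e_\varepsilon$ and $e_{\varepsilon'}$ agree on all elements and
automorphisms of level at most $i$.
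\end{itemize}
Use induction on the length. Let $\nu,\nu'$ be the words without their
last letters. If the last letters are equal, then
$s_\nu(i)=s_{\nu'}(i)$ and the induction hypothesis applies. If they
differ, then $s_\nu(i)=s_{\nu'}(i)\le r_{l-1}$ by (\ref{shift}). So
$e_\nu$ and $e_{\nu'}$ agree on the objects in question, and send them
to objects of level at most $r_{l-1}$. On these $e^0_{l-1}$ and
$e^1_{l-1}$ agree. This proves ($*$).

Attach a copy of the $k$-th marked model to each $f\in\F_k$. If
$f=f'\circ s_\varepsilon$, put $e_{ff'}=e_\varepsilon$. By ($*$) with
$i=n_k$ this does not depend on the choice of $\varepsilon$, either on
elements or on automorphisms. So we have a commuting directed system.
Let $C$ be the direct limit of the models, with elementary embeddings
$e_f:N_k\to C$. The types realized in $C$ are exactly those in $O$.

We show that $C$ is $\aleph_1$-like. If $x\in N_k$ has level $i$, call
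$f(i)$ the height of $e_f(x)$. This is well defined, and it is weakly
increasing with respect to $<$. Every nonzero level of $N_k$ contains a
marker, so uncountably many heights occur. Suppose $f,f'\in\F_k$ and
$f(i)=f'(i)$. Passing to a common upper bound of $f$ and $f'$ and using
($*$), we get $e_f(x)=e_{f'}(x)$. Thus each of the countably many pairs
$(k,x)$ contributes at most one element of any given height. So $C$ is
$\aleph_1$-like, and $C\models T^*$.

Let $f\in\F_k$ and $g\in G_k$. The automorphisms $e_{ff'}(g)$, for
$f'\ge f$, commute with the maps of the system. They therefore induce an
automorphism of $C$ that extends $e_fge_f^{-1}$. Any two tuples of $C$
lie in the range of a single $e_f$. Hence tuples of the same type are
conjugate in $C$.

It follows that types label $C$ by the countable structure $O$. It
remains to check (L5). A type that is not big has countably many
realizations over any $\bar a$, since $C\models T^*$. Suppose
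$q(\bar x,y)\in O$ is big, $q^-$ is the type of $\bar a$, and $c\in C$.
Let $p(\bar x,z)$ be the type of $(\bar a,c)$. Each formula of $q$
defines an unbounded set over $\bar a$, so
\[p(\bar x,z)\cup q(\bar x,y)\cup\{z<y\}\]
extends to a complete type. As $O\prec\bS(T^*)$, there is such a type in
$O$, and it is realized over $(\bar a,c)$. So the realizations of $q$
over $\bar a$ are unbounded in $C$. \qed

If the models of a complete theory $T$ are countable, then there are no
big types. In this case the countable structure given by
Lemma~\ref{vaught} is itself a symmetric model of $T$, by (B). Thus we
have:

\begin{corollary}
Every consistent countable theory of $L(Q_1)$ has a model whose
automorphism group has only countably many orbits on finite tuples.
\end{corollary}

\section{A logic with the weak Beth property}

\begin{theorem}\label{main}
Let $\Gamma$ be a countable $L(Q)$-theory in a vocabulary $\tau$, and let
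$\phi$ be an $L(Q)$-sentence in $\tau\cup\{R\}$. Exactly one of the
following holds.
\begin{enumerate}
\item There is a $\tau$-formula $\psi$ of $L(Q)$ such that
\[\Gamma\vdash\phi\leftrightarrow
\forall\bar x\,(R(\bar x)\leftrightarrow\psi(\bar x)).\]
\item There is an $L(Q)$-sentence $\sigma$, in a larger vocabulary, such
that $\Gamma\cup\{\sigma\}$ is consistent and, for every regular
$\aleph_\alpha$, in the $\alpha$-interpretation there is no model of
$\sigma$ in which $\phi$ has exactly one solution.
\end{enumerate}
\end{theorem}

\proof The two cases exclude each other by the Completeness Theorem.
Assume that 1 fails. If some model of $\Gamma$ has two solutions, let
$\sigma$ say that two new predicates are distinct solutions. So we may
assume that $\phi$ has at most one solution in each model of $\Gamma$.
This is then provable from $\Gamma$, and it remains true in forcing
extensions.

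The theory $\Gamma\cup\{\neg\phi(\psi):\psi\mbox{ a $\tau$-formula}\}$ is
consistent. Otherwise $\Gamma\vdash\bigvee_{i<n}\phi(\psi_i)$ for some
$\psi_0,\ldots,\psi_{n-1}$, and
$\bigvee_{i<n}(\phi(\psi_i)\wedge\psi_i(\bar x))$ would witness 1. So
$\Gamma$ has a completion $T$ with no definable solution.

We claim that, in some forcing extension, there is a complete theory
$T^*\supseteq T$ that has a symmetric model but no definable solution. If
the models of $T$ are countable, $T^*=T$ works without forcing. Otherwise
go to the extension of Proposition~\ref{generic}, where some
$A\models T$ has no solution at all, and apply Theorem~\ref{symmetric}
to $A$ in that extension. A definable solution for the theory $T^*$ of
the expansion would give a solution in $A$. This proves the claim.

Work in this extension. Let $C$ be a symmetric model of $T^*$, with the
labelling $\ell$ by $O$. By Proposition~\ref{definable}, no model of
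$\Th(O)$ has a solution. By the compactness of first order logic there is
a sentence $\eta\in\Th(O)$ such that
\begin{equation}\label{valid}
\eta\rightarrow\neg\exists p\,\hat\phi(p)\quad\mbox{is logically valid.}
\end{equation}
Only finitely many sorts and symbols of $O$ are involved in $\eta$,
$\hat\phi$ and the instances of (L1)--(L5) that
Lemma~\ref{translation}(1) needs for $\phi$. We count $O_d$ among these
sorts. Identify each element of such a sort with one tuple that carries
it as a label. Then these sorts and symbols, and the corresponding maps
$\ell$, become finitely many relations on $C$. Choose also a
$(2d+1)$-ary function $F$ on $C$ such that $F(\bar a,\bar b,\cdot)$ is an
automorphism sending $\bar a$ to $\bar b$ whenever
$\ell(\bar a)=\ell(\bar b)$. The resulting expansion of $C$ satisfies the
$L(Q)$-sentence $\sigma$ which says:
\begin{enumerate}
\item[(a)] The new relations code a model of $\eta$, together with maps
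$\ell$ into its sorts.
\item[(b)] The required instances of (L1)--(L5) hold. Here (L4) is
expressed by applying $\neg Q$ to the set of coordinates of the tuples in
a sort.
\item[(c)] If $\bar a$ and $\bar b$ are $d$-tuples with
$\ell(\bar a)=\ell(\bar b)$, then $F(\bar a,\bar b,\cdot)$ is a
permutation that sends $\bar a$ to $\bar b$ and is an automorphism for
the symbols of $\tau$ occurring in $\phi$.
\end{enumerate}
Thus $\Gamma\cup\{\sigma\}$ is consistent. Both this fact and
(\ref{valid}) concern formal proofs, so they hold in the ground model.

Return to the ground model. Suppose $\aleph_\alpha$ is regular and, in the
$\alpha$-interpretation, $\phi$ has exactly one solution in some model of
$\sigma$. The permutations in (c) send solutions to solutions, so they
preserve this one. It therefore has the form $\ell^{-1}X$. By (b) and
Lemma~\ref{translation}(1), $X$ is a solution in the structure coded in
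(a). This contradicts (\ref{valid}). \qed

\begin{corollary}
The logic $L(Q_1)$ has the weak Beth property. Moreover, if $\phi$ has
exactly one solution in each model of a countable theory $\Gamma$, then a
single formula of $L(Q_1)$ defines the solution in all these models.
\end{corollary}

\proof In case 2 of Theorem~\ref{main} the Completeness Theorem would
give a model of $\Gamma\cup\{\sigma\}$. So case 1 holds. \qed

In particular, the sentences of $L(Q_1)$ that have exactly one solution
in every structure form a recursively enumerable set, and forcing does
not change this set.

In the terminology of \cite{SV}, Keisler's logic frame for $L(Q_\alpha)$
is {\em complete} if every consistent sentence has a model in the
$\alpha$-interpretation.

\begin{corollary}
If Keisler's logic frame for $L(Q_{\alpha+1})$ is complete, then
$L(Q_{\alpha+1})$ has the weak Beth property. In particular this is so if
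$\aleph_\alpha^{<\aleph_\alpha}=\aleph_\alpha$, and it is so for every
$\alpha$ if $V=L$.
\end{corollary}

\proof Suppose $\phi$ has exactly one solution in each structure, in the
$(\alpha+1)$-interpretation. Apply Theorem~\ref{main}, where $\Gamma$
contains only the finitely many axioms for graphs of function symbols.
Completeness excludes case 2. The definition in case 1 is correct in this
interpretation because Keisler's axioms are sound for it. Under the two
stated hypotheses, completeness follows from the two-cardinal theorems of
Chang \cite{Ch} and Jensen \cite{Je}; see \cite[Chapter~V]{BF}. \qed

By Friedman's counterexample \cite{F73}, the assumption that solutions
always exist cannot be dropped. Our construction treats one cardinality
quantifier at a time, and we do not know how to adapt it to the logic
that is the main example of \cite{SV}.

\bigskip

\noindent{\bf Open Question:} Does $V=L$ imply that
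$L(Q_1,Q_2,Q_3,\ldots)$ has the weak Beth property?

\end{document}
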